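\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{fullpage}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\oQ}{\overline{\Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\df}{\operatorname{def}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture*}{Conjecture}

\title{Uniform Bounds for Isogeny Classes on Curves in $Y(1)^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

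\begin{document}
\begin{abstract}
In 2012, Habegger and Pila proved a modular analogue of the Mordell--Lang conjecture: a curve in $Y(1)^n$ which is not weakly special meets each isogeny class in a finite set. The Zilber--Pink conjecture predicts that the size of this set is bounded independently of the class. We prove this prediction. For each $D$ there is a constant $c(D)$ such that for every irreducible curve $C\subseteq Y(1)^n$ of degree at most $D$ which is not weakly special, and for every isogeny class $\Sigma$,
\[
\#(C\cap\Sigma)\leq c(D).
\]
This was known for CM classes and, by work of Freitag and Scanlon, for classes with transcendental coordinates. The main step bounds isogeny degrees polynomially in the degree of a field of definition, with no dependence on heights.
\end{abstract}
\maketitle

\section{Introduction}
By Faltings' theorem, a curve of genus at least two meets a finitely generated subgroup of its Jacobian in a finite set. Mazur asked whether the size of this set can be bounded using only the genus and the rank. Dimitrov, Gao and Habegger \cite{DGH21} and K\"uhne \cite{Kuh21} showed that it can.

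There is a parallel theory for the $j$-line $Y(1)=\A^1$, in which isogeny classes take the place of subgroups. Two points of $Y(1)^n(\C)=\C^n$ are \emph{isogenous} if, in each coordinate, they are the $j$-invariants of isogenous elliptic curves. Let $\Phi_N$ be the $N$-th modular polynomial. A subvariety of $Y(1)^n$ is \emph{weakly special} if it is an irreducible component of a locus given by equations $\Phi_N(x_i,x_k)=0$ and $x_i=\text{constant}$. Thus the weakly special plane curves are the modular curves $\Phi_N=0$ and the horizontal and vertical lines. A weakly special curve can contain infinitely many isogenous points. Habegger and Pila \cite{HP12} proved that no other curve does; see \cite{Pil14} for the statement over $\C$, and \cite{Orr15} for curves in $\mathcal{A}_g$. These proofs give bounds which depend on the height and the degree of a point of the class. The counterpart of Mazur's question asks to remove this dependence.

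\begin{conjecture*}
If $C\subseteq Y(1)^n$ is an irreducible curve which is not weakly special, then the number of points of $C$ in an isogeny class is bounded in terms of the degree of $C$.
\end{conjecture*}

This is an instance of the uniformity predicted by the Zilber--Pink conjecture, for which we refer to \cite{Pil22}: a long tuple of isogenous points of $C$ is an unlikely intersection in a power of $C$. Two cases are known. For classes of CM points, the bound is contained in the uniform Andr\'e--Oort theorem \cite{Pil11,Sca04}. For classes with transcendental coordinates, Freitag and Scanlon \cite{FS18} obtained explicit bounds by differential algebra, and Binyamini \cite{Bin17} improved them. Neither method applies to algebraic non-CM classes. Papas \cite{Pap26} has recently proved the Zilber--Pink conjecture for curves in $Y(1)^3$, but the unlikely intersections arising here lie on varieties of higher dimension.

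Our main result proves the conjecture.

\begin{theorem}\label{Thm_Main}
For each $D\in\Z^+$ there is a constant $c(D)$ with the following property. If $C\subseteq Y(1)^n$ is an irreducible curve over $\C$ of degree at most $D$ which is not weakly special, then every isogeny class $\Sigma\subseteq Y(1)^n(\C)$ satisfies
\[
\#(C\cap\Sigma)\leq c(D).
\]
\end{theorem}

Applying this to graphs of M\"obius transformations removes the transcendence hypothesis from the main example of \cite{FS18}, though without an explicit constant.

\begin{corollary}
There is an absolute constant $c$ such that for every automorphism $\psi\neq 1$ of $\mathbb{P}^1_\C$ and all $a,b\in\C$, at most $c$ numbers $x$ isogenous to $a$ have $\psi(x)$ isogenous to $b$. In particular, an arithmetic progression of distinct isogenous $j$-invariants has at most $c+1$ terms.
\end{corollary}

The arithmetic content of Theorem \ref{Thm_Main} is the degree bound below. For isogenous $a,b\in\C$, let $N(a,b)$ be the least $N$ with $\Phi_N(a,b)=0$. For isogenous points $P_i=(a_i,a_i')$ of $Y(1)^2$, let $N(P_1,\dots,P_m)$ be the largest of the numbers $N(a_i,a_k)$ and $N(a_i',a_k')$.

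\begin{theorem}\label{Thm_Degree}
Fix $D\in\Z^+$, and let $m$ be sufficiently large in terms of $D$. There are constants $\kappa$ and $m'$, depending only on $D$ and $m$, with the following property. Let $C\subseteq Y(1)^2$ be an irreducible curve over $\oQ$ of degree at most $D$ which is not weakly special. Then among any $m'$ distinct isogenous points of $C(\oQ)$ there are distinct points $P_1,\dots,P_m$ with
\[
N(P_1,\dots,P_m)\leq [\Q(P_1,\dots,P_m):\Q]^{\kappa}.
\]
\end{theorem}

Suppose that the degree of the field is much smaller than the isogeny degrees. By the period theorem of Gaudron and R\'emond \cite{GR14}, the $j$-invariants lying between the $a_i$ in the isogeny graph then have large height. Each of them is therefore close to the cusp at some place. We choose one of these auxiliary $j$-invariants so that, at such a place, many of the $a_i$ are close to the cusp at very different rates. A local argument, uniform in the place and in $C$, shows that this cannot happen. The choice is impossible when the $a_i$ branch apart at a single large prime power $\ell^s$, but in that case ramification above $\ell$ makes the degree large. Theorem \ref{Thm_Main} then follows by point counting, as developed by Habegger and Pila \cite{HP16}. We do not obtain an effective value of $c(D)$, and we do not treat subvarieties of dimension greater than one.

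\section{Background and Prior Results}

\subsection{Isogenies and heights}
Let $\cF$ be the standard closed fundamental domain for $\SL_2(\Z)$ in the upper half-plane, and let $\cF':=\{\tau:|\Re\tau|\leq 1,\ \Im\tau\geq 1/2\}$. For a matrix $g=(g_{ik})$, put $J(g,\tau):=g_{21}\tau+g_{22}$. The following is a variant of \cite[Lemma 5.2]{HP12}.

\begin{lemma}\label{Lem_Matrix}
If $\tau,\tau'\in\cF'$ and $\Phi_N(j(\tau),j(\tau'))=0$, then $\tau'=g\tau$ for an integer matrix $g$ of determinant $N$ with entries $O(N^2)$, and $1/2\leq|J(g,\tau)|\leq 2N$.
\end{lemma}
\begin{proof}
Take any integer matrix $g$ of determinant $N$ with $\tau'=g\tau$. Clearly $|J(g,\tau)|\geq 1/2$, so $\Im\tau'=N\Im\tau/|J(g,\tau)|^2\leq 4N\Im\tau$. By symmetry $\Im\tau\leq 4N\Im\tau'$, whence $|J(g,\tau)|\leq 2N$. Thus $g_{21},g_{22}\ll N$, and by symmetry $g_{11}\ll N$. To bound $g_{12}$, use the determinant if $g_{21}\neq0$, and use real parts otherwise.
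\end{proof}

Throughout, $\Omega$ denotes $\C$ or $\C_p$ with its standard absolute value. If $x\in\Omega$ is large (for $\C_p$, if $|x|>1$), then $x$ is the $j$-invariant of $\Omega^\times/q^\Z$, where
\[
q=q(x)=x^{-1}+744x^{-2}+\cdots
\]
is a series with integer coefficients. Consider a cyclic isogeny of degree $N$ from a curve $\Omega^\times/q^\Z$, and suppose that its kernel meets the image of the roots of unity in a group of order $M$. Then it factors as
\begin{equation}\label{Eqn_Tate}
\Omega^\times/q^\Z\longrightarrow\Omega^\times/q^{M\Z}\longrightarrow\Omega^\times/q_1^\Z,\qquad q_1^{N/M}=q^M,
\end{equation}
where the first map has degree $M$. In particular $\log|q_1|=(M^2/N)\log|q|$. For $\C_p$ we also have $\log q_1=(M^2/N)\log q$, where $\log\colon\C_p^\times\to\C_p$ is the Iwasawa logarithm.

Let $h$ be the absolute logarithmic Weil height. By \cite[Theorem 1.1]{Paz19}, isogenous $a,b\in\oQ$ satisfy
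\begin{equation}\label{Eqn_HeightDifference}
|h(a)-h(b)|\ll 1+\log N(a,b).
\end{equation}
We write $h_F$ for the stable Faltings height. Recall that $h_F(E)\ll 1+h(j(E))$, and that an isogeny of degree $N$ changes $h_F$ by at most $\frac12\log N$. We need the following case of the period theorem. Its linear dependence on the height is essential for us.

\begin{theorem}[{Gaudron, R\'emond \cite[\S1]{GR14}}]\label{Thm_Period}
Let $B$ be an abelian surface with a polarization $L$, over a number field $K\subseteq\C$ of degree $d$. Let $\omega$ be a period of $B$ which is not tangent to a proper abelian subvariety of $B_\C$, and let $\|\omega\|$ be its norm for the Riemann form of $L$. Then, with an absolute implied constant,
\[
(\deg_L B)^{1/2}\ll d\,\|\omega\|^2\max\bigl(1,\ h_F(B),\ \log\deg_L B,\ \log(d\|\omega\|^2)\bigr).
\]
\end{theorem}

\subsection{The isogeny class of a non-CM curve}\label{SubSect_Trees}
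Let $E$ be a non-CM elliptic curve. The $j$-invariants isogenous to $j(E)$ correspond bijectively to the homothety classes of lattices in $H_1(E,\Q)$. They therefore form the restricted product, over all primes $\ell$, of the vertex sets of the Bruhat--Tits trees $T_\ell$. Give each edge of $T_\ell$ length $\log\ell$, and let $\delta_\ell(a,b)$ be the distance between the $\ell$-components of $a$ and $b$. Then
\[
\delta(a,b):=\sum_\ell\delta_\ell(a,b)=\log N(a,b)
\]
is a metric on the class.

Let $A$ be a finite subset of the class. In the subtree of $T_\ell$ spanned by $A$, fix a longest path. Let $s_\ell$ be the largest number of edges between a point of $A$ and this path. By maximality, a point lying $s$ edges off the path projects to a vertex at least $s$ edges from each end. So the path has $\lambda_\ell+2s_\ell$ edges for some $\lambda_\ell\geq0$. Deleting $s_\ell$ edges at each end leaves a path of $\lambda_\ell$ edges, which we call the \emph{stem} of $A$ at $\ell$. The same observation shows that every point of $A$ is within $s_\ell$ edges of the stem. We define
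\[
\iota(A):=\prod_\ell\ell^{\lambda_\ell+3s_\ell}.
\]
This integer is divisible by $N(a,b)$ for all $a,b\in A$.

\subsection{Functional transcendence and point counting}
For an irreducible subvariety $W\subseteq Y(1)^n$, let $\langle W\rangle$ be the smallest weakly special subvariety containing $W$, and put $\df(W):=\dim\langle W\rangle-\dim W$. We use the Ax--Schanuel theorem for $j$ through the following consequence.

\begin{theorem}[Pila, Tsimerman \cite{PT16}]\label{Thm_AS}
Let $\tau_1,\dots,\tau_n$ be holomorphic maps from a disc to the upper half-plane, not all constant. Let $W$ be the Zariski closure of the image of $(j(\tau_1),\dots,j(\tau_n))$. Then $\C(\tau_1,\dots,\tau_n)$ has transcendence degree at least $\df(W)+1$ over $\C$.
\end{theorem}

The next statement is the finiteness theorem for geodesic-optimal subvarieties.

\begin{theorem}[{Habegger, Pila \cite[Proposition 6.6]{HP16}}]\label{Thm_Optimal}
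For each Zariski closed $V\subseteq Y(1)^n$ there is an integer $N_0$ with the following property. Every irreducible $W\subseteq V$ lies in an irreducible $W'\subseteq V$ such that $\df(W')\leq\df(W)$, and such that $\langle W'\rangle$ is a component of a locus given by equations $x_i=\textup{constant}$ and $\Phi_N(x_i,x_k)=0$, with $i\neq k$ and $N\leq N_0$.
\end{theorem}

Below, ``definable'' refers to the o-minimal structure $\R_{\mathrm{an},\exp}$, in which $j|_{\cF}$ is definable. We use the following form of the Pila--Wilkie theorem.

\begin{theorem}[{Habegger, Pila \cite[Corollary 7.2]{HP16}}]\label{Thm_Counting}
Let $Z\subseteq\R^a\times\R^b$ be definable and let $\eta>0$. There is a constant $c$ with the following property. Let $T\geq1$, and suppose that more than $cT^\eta$ points of $\R^b$ occur in a point of $Z$ whose first component is rational of height at most $T$. Then $Z$ contains a real analytic arc whose first component is semialgebraic and whose second component is non-constant.
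\end{theorem}

\section{Lower Bounds for Degrees and Heights}
Part (1) of the next proposition comes from ramification above $\ell$. The valuations of supersingular torsion points were determined by Smith \cite{Smi23}, and Bourdon and Genao \cite{BG24} used the resulting ramification to bound degrees from below in the isogeny classes of curves over $\Q$. We need only the sum of these valuations. In part (2), the choice of polarization follows the proof of the elliptic isogeny estimate in \cite{GR14}; see also \cite{LF16} for an application of periods to Cartan images.

\begin{proposition}\label{Prop_LowerBounds}
Let $A\subseteq\oQ$ be a finite subset of a non-CM isogeny class, contained in a number field $K$ of degree $d$, and put $\iota:=\iota(A)$. With absolute implied constants, we have:
\begin{enumerate}
\item $\ell^{s_\ell}\ll d$ for every prime $\ell$;
\item $\iota^{1/2}\ll d\,(1+h(a)+\log d+\log\iota)$ for every $a\in A$.
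\end{enumerate}
\end{proposition}
\begin{proof}
Choose an elliptic curve over $K$ with $j$-invariant in $A$. The absolute Galois group $G_K$ acts on each $T_\ell$ through its Tate module. It fixes the points of $A$, and hence the subtree which they span. For each $\ell$, choose a point of $A$ lying $s_\ell$ edges off the longest path, and project it to that path. These projections are the components of $j(E)$ for a curve $E/K$ in the class, and $N(j(E),a)\leq\iota$ for all $a\in A$.

From the $\ell$-component of $j(E)$ there issue three edge-disjoint $G_K$-fixed paths, with $u$, $u'$ and $s_\ell$ edges, where $u+u'=\lambda_\ell+2s_\ell$ and $u,u'\geq s_\ell$. In a suitable basis of the Tate module of $E$ they are given by the lines through $(1,0)$, $(0,1)$ and $(1,1)$. Thus $G_K$ acts through the ring
\[
R_\ell:=\{g\in M_2(\Z_\ell):\ \ell^u\mid g_{21},\ \ \ell^{u'}\mid g_{12},\ \ \ell^{s_\ell}\mid g_{11}-g_{22}\},
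\]
which has index $\ell^{\lambda_\ell+3s_\ell}$.

(1) Assume $s:=s_\ell\geq1$. Then $G_K$ acts on $E[\ell^s]$ by scalars. After an extension of bounded degree, $E$ is semistable at a place above $\ell$, whose absolute ramification index $e$ satisfies $e\ll d$. If the reduction is multiplicative or ordinary, inertia acts trivially on a cyclic quotient of $E[\ell^s]$ of order $\ell^s$. It then acts trivially on $E[\ell^s]$, and the Weil pairing gives $e\geq\varphi(\ell^s)$.

If the reduction is supersingular, then $E[\ell^s]$ lies in the formal group. The series $[\ell^s](t)/[\ell^{s-1}](t)$ has constant term $\ell$. By Weierstrass preparation, the product of the parameters of all points of exact order $\ell^s$ has the same valuation as $\ell$. These points are partitioned into the sets of generators of the $\ell^{s-1}(\ell+1)$ cyclic subgroups of order $\ell^s$. Each such set is Galois stable, so the product over it lies in the maximal ideal of the local field. Hence $e\geq\ell^{s-1}(\ell+1)$.

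(2) Embed $K$ in $\C$, and write $E(\C)=\C/\Gamma$ with $\Gamma=\Z+\Z\tau$ and $\tau\in\cF$. Evaluation at $(1,\tau)$ identifies $\End_\Z(\Gamma)$ with $H_1(E^2,\Z)$, and $G_K$ acts on its $\ell$-adic completions by left multiplication. So the rings $R_\ell$ define a sublattice of index $\iota$, which is $H_1(B,\Z)$ for an isogeny $B\to E^2$ over $K$. This sublattice contains the identity map. Thus $\omega:=(1,\tau)$ is a period of $B$. Since $E$ is non-CM, $\omega$ is not tangent to a proper abelian subvariety.

Put $b:=\lceil|\tau|^2\rceil$, and let $L$ be the pullback to $B$ of the product polarization of degrees $b$ and $1$ on the two factors. Then
\[
\deg_LB=2b\iota,\qquad\|\omega\|^2=\frac{b+|\tau|^2}{\Im\tau}\asymp b^{1/2}.
\]
Moreover $b^{1/2}\ll d(1+h(j(E)))$ and $h_F(B)\ll1+h(j(E))+\log\iota$. Theorem \ref{Thm_Period} and \eqref{Eqn_HeightDifference} now give the result.
\end{proof}

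\section{Isogenous Points Near the Cusp}
The goal of this section is the following local statement. Its constants depend neither on the place nor on the coefficients of the curve.

\begin{proposition}\label{Prop_Local}
For each $D\in\Z^+$ there are constants $k_0$ and $c_0$ with the following property. Fix an embedding $\oQ\subseteq\Omega$ and an integer $N\geq2$, and put $\Lambda:=c_0\log N$. Let $C\subseteq Y(1)^2$ be an irreducible curve over $\oQ$ of degree at most $D$ which is not weakly special. Then there are no isogenous points $P_i=(a_i,a_i')\in C(\oQ)$, $1\leq i\leq k_0$, such that $N(P_1,\dots,P_{k_0})\leq N$ and
\[
\log|a_1|\geq\Lambda,\qquad\log|a_{i+1}|-\log|a_i|\geq\Lambda\quad(1\leq i<k_0).
\]
\end{proposition}

As in the $G$-function method \cite{DO25,Pap26}, we turn isogenies between nearby curves into integral relations between periods. We use these relations only through the following observation.

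\begin{lemma}\label{Lem_Linear}
Let $\xi_0,\dots,\xi_r\in\Omega^\times$ be $\Z$-linear combinations of the same $r$ elements of $\Omega$, with coefficients between $-H$ and $H$, where $H\geq2$. Then $\bigl|\log|\xi_i/\xi_k|\bigr|\ll_r\log H$ for some $i\neq k$.
\end{lemma}
\begin{proof}
Cramer's rule gives a nontrivial relation $\sum n_i\xi_i=0$ with integers $n_i$ of size $H^{O_r(1)}$. Each nonzero $n_i$ has $\log|n_i|=O_r(\log H)$ in $\Omega$. The two largest terms of the relation have comparable absolute values.
\end{proof}

We first show that isogenous curves cannot approach one another at many different rates. For this we need a fine moduli space. Put $\nu:=3$, unless $\Omega=\C_3$, in which case put $\nu:=4$. Let $Y$ be the moduli scheme over $\Z[1/\nu,\zeta_\nu]$ of elliptic curves with a full level $\nu$ structure of fixed Weil pairing. Then $Y=\A^1\smallsetminus S$, with a coordinate $z$ for which
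\[
S=\mu_3,\quad j=\frac{27z^3(z^3+8)^3}{(z^3-1)^3}\qquad\text{or}\qquad S=\{0\}\cup\mu_4,\quad j=\frac{16(z^8+14z^4+1)^3}{z^4(z^4-1)^4},
\]
respectively.

\begin{lemma}\label{Lem_Interior}
There is an absolute constant $c$ with the following property. Let $N\geq2$, and let $z_0,\dots,z_5\in Y(\oQ)$ be distinct points whose $j$-invariants are isogenous, with $N(j(z_0),j(z_i))\leq N$. Put $R:=\min_{s\in S}|z_0-s|$ and $\epsilon_i:=|z_i-z_0|/R$. Then the inequalities
\[
\epsilon_i\leq N^{-c}\epsilon_{i+1}\quad(1\leq i\leq4),\qquad\epsilon_5\leq N^{-c}
\]
do not all hold.
\end{lemma}
\begin{proof}
Suppose that they hold, with $c$ large.

First let $\Omega=\C$. On the disc $|z-z_0|<R$ there is a univalent function $\tau(z)$ with $j(\tau(z))=j(z)$ and $\tau(z_0)\in\cF$. Its image contains no two points which differ by $3$. Put $\tau_i:=\tau(z_i)$. Koebe's theorems give $|\tau'(z_0)|R\ll1$ and $|\tau_i-\tau_0|\asymp|\tau'(z_0)|R\,\epsilon_i$. In particular $\tau_i\in\cF'$, so $\tau_i=g_i\tau_0$ as in Lemma \ref{Lem_Matrix}. The numbers $J(g_i,\tau_0)(\tau_i-\tau_0)$ are combinations of $1,\tau_0,\tau_0^2$ with integer coefficients $O(N^2)$. This contradicts Lemma \ref{Lem_Linear}.

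Next let $\Omega=\C_p$ and $|j(z_0)|>1$. Put $q_i:=q(j(z_i))$. Since $p\nmid\nu$, the formulas for $j$ give
\[
\epsilon_i=|j(z_i)/j(z_0)-1|=|\log q_i-\log q_0|.
\]
By \eqref{Eqn_Tate}, $\log q_i-\log q_0$ is $\log q_0$ times a rational number of height at most $N$. So $\epsilon_1/\epsilon_2\geq N^{-2}$, a contradiction.

Finally let $\Omega=\C_p$ and $|j(z_0)|\leq1$, so that $R=1$. Over the ring of integers $\mathcal{O}$ of a finite extension of $\Q_p$, the points $z_i$ give elliptic curves $E_i$ with good reduction, and there are isogenies $\psi_i\colon E_0\to E_i$ of degree at most $N$. Modulo the ideal $I_i:=(z_i-z_0)$, the curve $E_i$ is identified with $E_0$. So $\psi_1,\dots,\psi_5$ reduce to nonzero endomorphisms $\overline\psi_i$ of the special fiber of $E_0$. These lie in a lattice of rank at most $4$, and their Gram matrix for the degree pairing has integer entries $O(N)$. Hence there is a nontrivial relation $\sum n_i\overline\psi_i=0$ with integers $n_i=O(N^4)$. Let $k\geq2$ be the largest index with $n_k\neq0$, and put $b:=n_k\deg\psi_k$. The homomorphism
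\[
-\Bigl(\sum_{i<k}n_i\psi_i\Bigr)\circ\widehat\psi_k\colon E_k\to E_0
\]
is defined modulo $I_{k-1}$. It equals $[b]$ on the special fiber, and hence also modulo $I_k$ by rigidity.

Put $I:=I_{k-1}+I_k^2$, so that $I_k/I$ has square zero. By the Serre--Tate and Grothendieck--Messing theorems \cite[Chapter V]{Mes72}, a homomorphism $E_k\to E_0$ modulo $I_k$ induces a map on first de Rham cohomology modulo $I$, and it lifts modulo $I$ exactly when this map preserves the Hodge filtration. The obstruction lies in a free $\mathcal{O}/I$-module of rank one. It is additive in the homomorphism, and compatible with enlarging $I$. Since $[b]$ lifts, the obstruction to lifting the identity is killed by $b$. Our inequalities show that $I':=b^{-1}I$ is strictly contained in $I_k$. So the identity lifts to an isomorphism $E_k\to E_0$ modulo $I'$. This isomorphism respects the level structures, since the $\nu$-torsion is \'etale. Thus $z_k-z_0\in I'$, a contradiction.
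\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop_Local}]
Suppose that such points exist, with $k_0$ and $c_0$ large. Implied constants depend only on $D$.

Let $x,x'$ be the coordinates on $C$; both are non-constant. Write $\{\,\cdot\,,\cdot\,\}$ for the Schwarzian derivative. It is classical that $Q(x):=\{\log q(x),x\}$ lies in $\Q(x)$. Consider the rational function
\[
\cS:=Q(x')\Bigl(\frac{dx'}{dx}\Bigr)^2+\{x',x\}-Q(x)
\]
on $C$. If $x=j(\tau)$ and $x'=j(\tau')$ locally over $\C$, then $\cS=\{\tau',\tau\}(d\tau/dx)^2$. If this vanished identically, $\tau'$ would be a M\"obius function of $\tau$. Since $\df(C)=1$, that would contradict Theorem \ref{Thm_AS}. So $\cS\neq0$.

\smallskip
\emph{Step 1: passing to an annulus.} Let $\widetilde C$ be the smooth projective model of the possibly reducible curve $\{(x,z):(x,j(z))\in C\}$. Call a value of $x$ \emph{bad} if it is a branch value of $x$ on $\widetilde C$, or lies under a zero or pole of one of the functions
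\begin{equation}\label{Eqn_Functions}
z-s\quad(s\in S),\qquad dz/dx,\qquad\cS.
\end{equation}
There are $O(1)$ bad values. We use $q=q(x)$ as a coordinate near $x=\infty$, and we measure distances by $\log|q|=-\log|x|+O(1)$. As $k_0$ is large, some closed annulus in the $q$-disc has no bad value and contains many of the $a_i$, each at distance at least $\Lambda/2$ from its boundary.

Over this annulus, $\widetilde C$ is finite \'etale of degree $O(1)$. After we remove collars of width $O(1)$, it becomes a disjoint union of annuli, each with a coordinate $t$ such that $t^e=q$ for some $e=O(1)$. This is clear over $\C$. Over $\C_p$ it holds by \cite[Theorem 6.3.5]{Ber93} when $p$ exceeds the degree, since the cover is then tame. For the finitely many remaining $p$ it is L\"utkebohmert's theorem \cite[\S2]{Lut93}, in which the width of the collars depends only on $p$ and the degree. One of these annuli contains lifts of nine of our points. Relabel them as $P_1,\dots,P_9$, with parameters $t_1,\dots,t_9$. The numbers $\log|t_i|$ are at distance $\gg\Lambda$ from one another and from the boundary.

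We will shrink the annulus a bounded number of times, keeping this property. Call an analytic function \emph{small} if it is $O(\exp(-c'\Lambda))$ on the annulus, for some $c'=c'(D)>0$. Call it \emph{monomial of exponent $r$} if it equals $bt^r(1+w)$, where $b\in\Omega^\times$, $r=O(1)$ is an integer, and $w$ is small. Put $\theta:=t\,d/dt$. We need two facts.
\begin{enumerate}
\item[(i)] The functions \eqref{Eqn_Functions} and $\theta x$ are monomial.
\item[(ii)] If $\theta g$ is monomial, then its exponent is nonzero. If $\theta g$ is a constant plus a monomial function of exponent $r\neq0$, then $g$ minus its constant Laurent coefficient is monomial of exponent $r$.
\end{enumerate}
For $\theta x$, (i) follows from the $q$-expansion of $j$. Let $f$ be one of the functions \eqref{Eqn_Functions}. It is a unit on the annulus. Over $\C_p$ it therefore equals $bt^r(1+w)$, where $w$ has no constant term and $|w|<1$, so $w$ is small after shrinking. Also $f$ and $x$ satisfy a polynomial equation of degree $O(1)$, two terms of which have equal absolute value on infinitely many circles. This gives $r=O(1)$.

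Over $\C$, write $f=bt^r\exp(w)$ with $w=\sum_{n\neq0}w_nt^n$. By o-minimality, the zero set of $\Re f$ on a circle $|t|=\rho$ has $O(1)$ components. So $\arg f$ has bounded oscillation on each circle, which gives $r=O(1)$ and $\Im w=O(1)$. Hence $w_n\rho^n-\overline{w_{-n}}\rho^{-n}=O(1)$. Using this on both boundary circles, we see that $w_nt^n=O(1)$ on the annulus, uniformly in $n$. So $w$ is small after shrinking. This proves (i).

The first part of (ii) holds because $\theta g$ has no constant term. For the second, write the monomial function as $bt^r(1+\sum w_nt^n)$. After we remove collars of width $1$, Cauchy's estimates bound $|w_nt^n|$ by $\exp(-|n|_\infty)$ times a small quantity. We may then integrate term by term, since $|1/n|\leq|n|_\infty$ in $\Omega$ for every integer $n\neq0$.

\smallskip
\emph{Step 2: the second coordinate is near the cusp.} Suppose that $z-s$ has exponent $0$ for every $s\in S$. Then $(z(t_i)-z(t_k))/(z(t_k)-s)$ is small for all $i,k,s$. The function $\theta z=(dz/dx)\,\theta x$ is monomial, so by (ii) there is a constant $z_*$ such that $z-z_*$ is monomial of nonzero exponent. Order the points by the size of $|z(t_i)-z_*|$. The first six then contradict Lemma \ref{Lem_Interior}.

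So some $z-s$ has nonzero exponent. Let $s'\neq s$ be another element of $S$. If $z-s$ were small on one long subannulus and $1/(z-s)$ were small on another, then $z-s'$ would have exponent $0$ on the first and nonzero exponent on the second. Hence, after shrinking, one of $z-s$ and $1/(z-s)$ is small throughout. The formulas for $j$ show that $1/x'$ is small, and monomial of nonzero exponent.

\smallskip
\emph{Step 3: comparing the two Tate parameters.} We can now write
\[
q':=q(x')=bt^r\exp(f)
\]
with $r\neq0$ and $f$ small. Put $\phi:=(1+\theta f/r)^{-1/2}$, so that $\phi-1$ is small. Up to a constant factor $\phi=(\theta\log q')^{-1/2}$, and so
\[
\theta^2\phi=-\tfrac12\{\log q',\log t\}\,\phi=-\tfrac12\,\cS\cdot(\theta x)^2\,\phi.
\]
By (i), the right side is monomial, say of exponent $\mu$. By (ii), $\mu\neq0$, and $\phi$ is a constant close to $1$ plus a small monomial function of exponent $\mu$. Hence $\theta f=r(\phi^{-2}-1)$ is a constant plus a monomial function of exponent $\mu$. Apply (ii) once more and absorb a constant into $b$. Then $f$ itself is monomial of exponent $\mu$. In particular, the values $f(t_i)$ are nonzero and
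\begin{equation}\label{Eqn_Separated}
\bigl|\log|f(t_i)/f(t_k)|\bigr|\gg\Lambda\qquad(i\neq k).
\end{equation}

Let $q_i,q_i'$ be the values of $q,q'$ at $t_i$. Over $\C_p$ we have
\[
ef(t_i)=e\log q_i'-r\log q_i-e\log b.
\]
Multiply by $N(a_1,a_i)N(a_1',a_i')$. By \eqref{Eqn_Tate}, the result is a combination of $\log q_1'$, $\log q_1$ and $\log b$ with integer coefficients of size $N^{O(1)}$.

Over $\C$, write $q_i$, $q_i'$ and $b$ as the values of $\exp(2\pi\sqrt{-1}\,\cdot)$ at $\tau_i\in\cF$, $\tau_i'\in\cF$ and $\beta$, where $|\Re\beta|\leq1/2$. Then
\[
\frac{ef(t_i)}{2\pi\sqrt{-1}}=e\tau_i'-r\tau_i-e\beta+n_i
\]
with $n_i\in\Z$, and taking real parts shows $n_i=O(1)$. Write $\tau_i=g_i\tau_1$ and $\tau_i'=g_i'\tau_1'$ as in Lemma \ref{Lem_Matrix}, and multiply by $J(g_i,\tau_1)J(g_i',\tau_1')$. The result is a combination of the eight squarefree monomials in $\tau_1,\tau_1',\beta$, with integer coefficients of size $N^{O(1)}$.

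In both cases the multipliers have absolute value between $N^{-O(1)}$ and $N^{O(1)}$. For large $c_0$, Lemma \ref{Lem_Linear} therefore contradicts \eqref{Eqn_Separated}.
\end{proof}

\section{The Proof of Theorem \ref{Thm_Degree}}
To apply Proposition \ref{Prop_Local} we must find a suitable place. Given a $j$-invariant $b$ of large height, the next lemma provides a place at which the size of each $a_i$ is governed by its distance from $b$. We write $\sigma_0$ for the divisor function.

\begin{lemma}\label{Lem_Place}
Let $b,a_1,\dots,a_k\in\oQ$ lie in one non-CM isogeny class, and put $N_i:=N(b,a_i)$. Suppose that $h(b)/\log(2\max N_i)$ exceeds a sufficiently large absolute constant. Then there are an embedding $\oQ\subseteq\Omega$, a real number $y>0$ and positive integers $M_i\leq8k\,\sigma_0(N_i)$ such that, with
\[
y_i:=y\,M_i^2/N_i,
\]
one of the following holds:
\begin{enumerate}
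\item $\Omega=\C_p$, $y=\log|b|$, and $\log|a_i|=y_i$ for all $i$;
\item $\Omega=\C$, $y\gg h(b)$, and $\log|a_i|=y_i+O(1)$ whenever $y_i\geq2\pi$.
\end{enumerate}
Here $\log$ is replaced by $\log^+$ in \textup{(2)} if $|a_i|<1$.
\end{lemma}
\begin{proof}
Fix cyclic isogenies of degree $N_i$ from $b$ to $a_i$. For $M\mid N_i$, let $b_{i,M}$ be the $j$-invariant of the quotient by the subgroup of order $M$ in the $i$-th kernel. Let $F$ be a number field containing all these numbers. For each place $v$ of $F$, fix an embedding $\oQ\subseteq\Omega$ inducing it, and put $n_v:=[F_v:\Q_v]/[F:\Q]$. For $a\in F$ put $y_v(a):=\log^+|a|_v$ if $v$ is finite. If $v$ is infinite, write $a=j(\tau)$ with $\tau\in\cF$ and put $y_v(a):=2\pi\Im\tau=\log^+|a|_v+O(1)$. Then
\[
H(a):=\sum_vn_vy_v(a)=h(a)+O(1).
\]
By \eqref{Eqn_HeightDifference} and our hypothesis, $H(b_{i,M})\leq2H(b)$.

Choose $v$ at random with probability $n_vy_v(b)/H(b)$. At $v$ the curve with invariant $b$ is $\Omega^\times/q^\Z$, with $-\log|q|=y_v(b)$. Let $M_i$ be the integer attached to the $i$-th isogeny by \eqref{Eqn_Tate}. If $M_i=M$, then $y_v(b_{i,M})=My_v(b)$. So this event has probability at most $H(b_{i,M})/(MH(b))\leq2/M$. Summing over $i$ and over the divisors $M$ of $N_i$, we find that some $M_i$ exceeds $8k\,\sigma_0(N_i)$ with probability at most $1/4$. The probability that $v$ is infinite with $y_v(b)<H(b)/2$ is at most $1/2$. Choose $v$ outside both events, put $y:=y_v(b)$, and apply \eqref{Eqn_Tate}.
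\end{proof}

Call a finite metric space \emph{$\epsilon$-equilateral} if all its nonzero distances are at least $1-\epsilon$ times its diameter. Call it \emph{lacunary} if it can be ordered as $a_1,\dots,a_m$ so that, whenever $i<k$, the distance from $a_i$ to $a_k$ is at least $10$ times the diameter of $\{a_1,\dots,a_{k-1}\}$. Both properties pass to subsets. The following dichotomy is known \cite{Mat92,BLMN05}; we include its short proof.

\begin{lemma}\label{Lem_Ramsey}
Given $m\geq3$ and $0<\epsilon<1$, every sufficiently large finite metric space has an $m$-element subset which is $\epsilon$-equilateral or lacunary.
\end{lemma}
\begin{proof}
A set all of whose triples are $\epsilon/2$-equilateral is $\epsilon$-equilateral. So by Ramsey's theorem we may assume that no triple is $\epsilon/2$-equilateral. Color pairs by their distance up to a factor $1-\epsilon/2$. By Ramsey's theorem again, a subset of diameter $\Delta>0$ has $O_\epsilon(1)$ points at mutual distance at least $\Delta/100$. Hence a proportion $\gg_\epsilon1$ of it has diameter at most $\Delta/50$. Iterating, we get sets $X_1\subseteq\dots\subseteq X_m$ whose diameters are positive and grow by a factor of at least $50$ at each step. Choose $a_1\in X_1$, and for $k>1$ choose $a_k\in X_k$ as far from $a_1$ as possible. These points are lacunary.
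\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_Degree}]
Let $k_0$ be as in Proposition \ref{Prop_Local}, and set
\[
k_1:=k_0+1,\qquad k_2:=20k_1^2,\qquad\epsilon:=\frac1{k_2},\qquad\gamma:=\frac{\epsilon^2}{2k_1k_2},\qquad k_3:=k_0(4/\gamma)^{32/\gamma}.
\]
Let $m$ be at least the Ramsey number for a clique of size $k_2$ or an independent set of size $k_3+1$.

Each value of either coordinate is taken at most $D$ times on $C$. Also, for given $a$ and $N'$, the number of $b$ with $N(a,b)\leq N'$ is bounded in terms of $N'$. So for any $N'$, any sufficiently large set of isogenous points of $C$ has a large subset in which all isogeny degrees between distinct points exceed $N'$, in both coordinates. By Lemma \ref{Lem_Ramsey}, it then contains $m$ points $P_i=(a_i,a_i')$ which are, in each non-CM coordinate, $\epsilon$-equilateral or lacunary for the metric $\delta$. Put
\[
N:=N(P_1,\dots,P_m),\qquad\rho:=\log N,\qquad K:=\Q(P_1,\dots,P_m),\qquad d:=[K:\Q].
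\]
It suffices to find $N'$ and $\kappa$ such that all such tuples satisfy $N\leq d^\kappa$. If there are none, we get a sequence of such tuples, on varying curves $C$, in which all isogeny degrees between distinct points tend to infinity and $d=N^{o(1)}$. Asymptotic notation refers to this sequence. We may assume that $N$ is attained in the first coordinate.

The $a_i$ are non-CM. Otherwise Siegel's bound on class numbers shows that their discriminants are $N^{o(1)}$. Their preimages in $\cF$ are then related by maps $\tau\mapsto\alpha\tau+\beta$ with $\alpha,\beta\in\Q$ of height $N^{o(1)}$, which gives the absurd $N=N^{o(1)}$.

Let $A\subseteq\{a_1,\dots,a_m\}$ satisfy $\iota(A)\geq N^{1/2}$. Since $\log\iota(A)=O(\rho)$, Proposition \ref{Prop_LowerBounds}(2) and \eqref{Eqn_HeightDifference} give
\begin{equation}\label{Eqn_LargeHeight}
h(b)\geq\iota(A)^{1/2}N^{-o(1)}\qquad\text{whenever }\delta(b,a_1)=O(\rho).
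\end{equation}
So Lemma \ref{Lem_Place} applies to any such $b$, with $M_i=N^{o(1)}$. In its $p$-adic alternative, $y_i$ is a positive integer multiple of $(\log p)/e$, where $e\leq d$ is a ramification index of $K$. Thus
\begin{equation}\label{Eqn_Discrete}
y_i\geq N^{-o(1)}\qquad\text{if }\Omega=\C_p.
\end{equation}
In each of three cases we will choose $b$ so that $k_0$ of the $y_i$, and their mutual differences, exceed a fixed positive power of $N$. This contradicts Proposition \ref{Prop_Local}.

\smallskip
\emph{Case 1: $a_1,\dots,a_m$ is lacunary, in this order.} Take $b:=a_1$, and apply Lemma \ref{Lem_Place} to $a_2,\dots,a_m$. We have $N_m\geq N^{9/10}$, while $N_i\leq N^{1/10}$ and $N_{i+1}\geq N_i^{10}$ for $2\leq i<m$. Also $y_i=yN_i^{-1+o(1)}$. Now $y\geq N^{1/2-o(1)}$: over $\C$ this follows from \eqref{Eqn_LargeHeight}, and over $\C_p$ from \eqref{Eqn_Discrete} with $i=m$. Hence $y_2,\dots,y_{m-1}$ exceed $N^{1/3}$, and each is at least twice the next, as required.

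\smallskip
From now on $(1-\epsilon)\rho\leq\delta(a_i,a_k)\leq\rho$ for $i\neq k$. Call a pair \emph{smooth} if $\delta_\ell(a_i,a_k)<\gamma\rho$ for all $\ell$. By the choice of $m$, one of the next two cases occurs.

\smallskip
\emph{Case 2: there is a set $A$ of $k_2$ of the $a_i$ in which all pairs are smooth.} With the notation of \S\ref{SubSect_Trees}, put $U:=\sum\lambda_\ell\log\ell$ and $V:=\sum s_\ell\log\ell$, so that $\log\iota(A)=U+3V$. Each edge of a stem separates at most half of all ordered pairs from $A$. Averaging the distance over these pairs, as in Plotkin's bound for codes \cite{Plo60}, we obtain
\begin{equation}\label{Eqn_Plotkin}
(1-2\epsilon)\rho\leq(1-1/k_2)(1-\epsilon)\rho\leq U/2+2V.
\end{equation}
For $a_i\in A$, let $B_i$ be the sum over $\ell$ of the mean distance in $T_\ell$ from $a_i$ to the two ends of the stem. Then $B_i\leq U/2+V$. Choose $k_1$ points of $A$, and label them so that $B_1\geq\dots\geq B_{k_1}$.

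We choose $b$ at random, with independent components. Its $\ell$-component is each end of the stem with probability $1/4$, and is the $\ell$-component of $a_i$ with probability
\[
p_i:=\frac{i}{k_1(k_1+1)}\qquad(1\leq i\leq k_1).
\]
Note that $\sum p_i=1/2$ and $p_1=p_{i+1}-p_i\geq10\epsilon$. The expected value $f_i$ of $\delta(b,a_i)$ satisfies
\[
B_i/2+(1/2-p_i)\rho-\epsilon\rho\ \leq\ f_i\ \leq\ B_i/2+(1/2-p_i)\rho.
\]
Hence $f_i-f_{i+1}\geq9\epsilon\rho$, and by \eqref{Eqn_Plotkin},
\[
f_1\leq\Bigl(\frac U4+\frac V2\Bigr)+\Bigl(\frac U4+V+\epsilon\rho\Bigr)-10\epsilon\rho=\frac12\log\iota(A)-9\epsilon\rho.
\]
The diameters of $A$ in the trees $T_\ell$ are each less than $\gamma\rho$, and their sum is at most $k_2\rho$. So $\delta(b,a_i)$ has variance at most $\gamma k_2\rho^2=\epsilon^2\rho^2/(2k_1)$. By Chebyshev's inequality, some $b$ has $|\delta(b,a_i)-f_i|\leq\epsilon\rho$ for all $i\leq k_1$.

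Apply Lemma \ref{Lem_Place} to this $b$. Then $y_{i+1}/y_i\geq N^{7\epsilon-o(1)}$. Moreover $y_1\geq N^{-o(1)}$: over $\C$ this follows from \eqref{Eqn_LargeHeight} and the bound for $f_1$, and over $\C_p$ it is \eqref{Eqn_Discrete}. So $y_2,\dots,y_{k_1}$ are as required.

\smallskip
\emph{Case 3: there is a set $A$ of $k_3+1$ of the $a_i$ in which no pair is smooth.} Relabel its points as $b,a_1,\dots,a_{k_3}$. By Proposition \ref{Prop_LowerBounds}(1), we have $s_\ell\log\ell=o(\rho)$ uniformly in $\ell$. So each point of $A$ is within distance $o(\rho)$ of each stem. Orient the stems, and let $w_{i,\ell}$ be the signed distance from the projection of $b$ to the projection of $a_i$ on the stem at $\ell$. The vectors $w_i:=(w_{i,\ell})_\ell$ satisfy
\[
\|w_i\|_1\leq\rho,\qquad\|w_i-w_k\|_\infty\geq0.9\gamma\rho\quad(i\neq k),\qquad0\leq\delta_\ell(b,a_i)-|w_{i,\ell}|=o(\rho).
\]

Let $\cP$ be the set of primes $\ell$ with $|w_{i,\ell}|\geq\gamma\rho/4$ for some $i$. The restrictions of the $w_i$ to $\cP$ are $0.9\gamma\rho$-separated points of the cube $[-\rho,\rho]^{\cP}$. So $k_3\leq(4/\gamma)^{\#\cP}$, and $\#\cP\geq32/\gamma$. With $N_i=N(b,a_i)$, it follows that
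\[
\iota(A)\geq\operatorname{lcm}(N_1,\dots,N_{k_3})\geq N^8.
\]
Apply Lemma \ref{Lem_Place}. We claim that $y\geq N^{4-o(1)}$. Over $\C$ this follows from \eqref{Eqn_LargeHeight}. Over $\C_p$, write $y=n(\log p)/e$ with $n\in\Z^+$, which is possible as $b\in K$. Each $nM_i^2/N_i$ is an integer. Thus $\operatorname{lcm}(N_1,\dots,N_{k_3})$ divides $n\prod M_i^2$, and the claim follows. In particular $y_i\geq y/N\geq N$, and any two unequal $y_i$ differ by at least $y/N^2\geq N$.

It remains to find $k_0$ distinct values among the $y_i$. Say that $k$ \emph{resembles} $i$ if $\bigl||w_{k,\ell}|-|w_{i,\ell}|\bigr|\leq\gamma\rho/10$ for all $\ell$. For fixed $i$, at most $4/\gamma$ primes have $|w_{i,\ell}|\geq\gamma\rho/4$. If $k$ and $k'$ resemble $i$, and $w_k$ and $w_{k'}$ have the same signs at these primes, then $\|w_k-w_{k'}\|_\infty\leq0.7\gamma\rho$, and so $k=k'$. Hence at most $2^{4/\gamma}$ indices resemble $i$, and we can choose $k_0$ indices none of which resembles another. For two of them, some prime power of size at least $N^{\gamma/10-o(1)}$ divides the numerator or the denominator of the reduced fraction $N_i/N_k$. Since $M_i$ and $M_k$ are $N^{o(1)}$, we conclude that $y_i\neq y_k$.
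\end{proof}

\section{The Proof of Theorem \ref{Thm_Main}}
Since $C$ is not weakly special, it has two non-constant coordinates which satisfy no modular relation. The projection to these coordinates has fibers of size at most $D$, and its image has degree at most $D$. So we may assume $n=2$.

Call a plane curve \emph{admissible} if it is irreducible, has degree at most $D$, and is not weakly special. Only finitely many modular curves have degree at most $D$, so this is a constructible condition over $\Q$ on the coefficients. The admissible curves with a given number of distinct marked points, satisfying given modular relations, thus form a constructible set over $\Q$. If this set has a complex point, it has an algebraic one. So we may assume that $C$ and $\Sigma$ are defined over $\oQ$.

Let $r:=D(D+3)/2$, the dimension of the projective space of polynomials of degree at most $D$. Fix $m>D^2+D+r+2$ to which Theorem \ref{Thm_Degree} applies, with exponent $\kappa$. Let $V\subseteq(Y(1)^2)^m$ be the closed set of $m$-tuples of points at which some nonzero polynomial of degree at most $D$ vanishes. Let $N_0\geq1$ be given by Theorem \ref{Thm_Optimal} for $V$. Let $V^\circ\subseteq V$ consist of the tuples which lie on an admissible curve, and in which no two of the $2m$ coordinates satisfy a relation $\Phi_N=0$ with $N\leq N_0$. In particular, the coordinates of such a tuple are distinct. Finally, let $Z$ be the definable set of all
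\[
\bigl((g_i,g_i')_i,\ (\tau_i,\tau_i')_i\bigr)\in\GL_2^+(\R)^{2m}\times\cF^{2m}
\]
such that $\tau_i=g_i\tau_1$ and $\tau_i'=g_i'\tau_1'$ for all $i$, and $(j(\tau_i),j(\tau_i'))_i\in V^\circ$.

Let $N'\geq N_0$ be large, and suppose that $\#(C\cap\Sigma)$ is large in terms of $D$ and $N'$. By B\'ezout's theorem, boundedly many points of $C$ lie on the curves $\Phi_N=0$ with $N\leq N'$. Each point of $C$ has a coordinate so related to a coordinate of only boundedly many others. We may therefore pass to a large subset of $C\cap\Sigma$ with no such relations. Theorem \ref{Thm_Degree} then gives a tuple $(P_1,\dots,P_m)\in V^\circ$ with $N:=N(P_1,\dots,P_m)>N'$ which has at least $N^{1/\kappa}$ conjugates over $\Q$. These conjugates lie in $V^\circ$ and satisfy the same modular relations. By Lemma \ref{Lem_Matrix}, each gives a point of $Z$ whose matrices have integer entries $O(N^2)$.

Apply Theorem \ref{Thm_Counting} with $\eta=1/(4\kappa)$. If $N'$ is large enough, we obtain a real analytic arc in $Z$, with parameter $t$. On it the matrix entries are algebraic functions of $t$, and the points
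\[
P_i(t):=\bigl(j(\tau_i(t)),j(\tau_i'(t))\bigr)
\]
are not all constant. We will show that no such arc exists.

Extend all these functions holomorphically to a small disc, and let $W\subseteq V$ be the Zariski closure of the image of $(P_1(t),\dots,P_m(t))$. The functions $\tau_i,\tau_i'$ are algebraic over $\C(t,\tau_1,\tau_1')$, so $\df(W)\leq2$ by Theorem \ref{Thm_AS}. Let $W'\supseteq W$ be as in Theorem \ref{Thm_Optimal}. Since $W'$ meets $V^\circ$, no modular equation occurs in the description of $\langle W'\rangle$. Thus $\langle W'\rangle$ is obtained by fixing some coordinates and leaving the others free.

Let $u_1$ be the number of indices $i$ for which the $i$-th point has at least one free coordinate, and $u_2$ the number for which it has two. Then $\dim\langle W'\rangle=u_1+u_2$. A point with exactly one free coordinate moves on a horizontal or vertical line. These lines are distinct, because $W'$ meets $V^\circ$. So a nonzero polynomial of degree at most $D$ vanishes identically on at most $D$ of them, and the tuples of $\langle W'\rangle$ at which it vanishes form a set of dimension at most $u_2+D$. Letting the polynomial vary, we get $\dim W'\leq r+u_2+D$. As $\df(W')\leq2$, it follows that $u_1\leq r+D+2$.

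Hence more than $D^2$ of the points $P_i(t)$ are constant, and they are distinct. By B\'ezout's theorem, the admissible curve through $P_1(t),\dots,P_m(t)$ is the same curve $C_0$ for all real $t$. Choose $i$ and $k$ with $P_i(t)$ constant and $P_k(t)$ non-constant. Then $\tau_i$ and $\tau_i'$ are constant, so
\[
\tau_k=g_kg_i^{-1}\tau_i\qquad\text{and}\qquad\tau_k'=g_k'(g_i')^{-1}\tau_i'
\]
are algebraic over $\C(t)$. But the image of $P_k(t)$ has Zariski closure $C_0$, and $\df(C_0)=1$. This contradicts Theorem \ref{Thm_AS}, and completes the proof. \qed

\end{document}
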